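# Algebraicity for spin systems on planar maps: a finiteness criterion and an ADE classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tutte's equation for planar maps whose half-edges carry $n$ states has $n$ noncommuting catalytic variables. We prove that its solution is algebraic whenever an algebra defined by the local weights satisfies a finiteness condition. For the Potts model with colour-dependent weights we obtain a complete classification. The series counting maps by root degree is algebraic if a star-shaped graph attached to the model is a Dynkin diagram, and otherwise it is generically not even D-finite. In particular, every three-state spin system on planar maps, or on cubic planar maps, has an algebraic generating function.

**Keywords:** catalytic variables, algebraic series, planar maps, Potts model, preprojective algebras

## 1 Introduction

Tutte's recursive method turns many counting problems on planar maps into discrete differential equations (DDEs) with one catalytic variable. Let $\mathbb K$ be a field of characteristic $0$ and put $\Delta G:=(G(v)-G(0))/v$. A system of DDEs has the shape

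$$G_i=f_i(v)+s\,Q_i\big(s,v,(\Delta^lG_j)_{1\le j\le r,\ 0\le l\le k}\big),\qquad 1\le i\le r, \tag{1}$$

where the $f_i$ and $Q_i$ are polynomials over $\mathbb K$. *Such a system has exactly one solution in $\mathbb K[v][[s]]^r$, and the $G_i$ are algebraic over $\mathbb K(s,v)$.* This is due to Bousquet-Mélou and Jehanne [6] for $r=1$ and to Notarantonio and Yurkevich [20, Theorem 1] in general. We call it the DDE theorem.

When maps carry spins, the recursion has to remember the whole word of states around the root, and the resulting equation is no longer of the form (1). We give a general criterion for its solution to be algebraic nevertheless.

A *vertex model* consists of letters $X_1,\dots,X_n$, an invertible symmetric matrix $C\in\mathbb K^{n\times n}$, and weights $g(w)\in\mathbb K$ for non-empty words $w$, invariant under cyclic shifts. Take a rooted planar map and write a letter on each half-edge. Its weight is the product of the following factors:

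- $zC_{ij}$ for each edge with letters $X_i,X_j$;
- $g(w)$ for each non-root vertex around which one reads $w$ counterclockwise;
- $t$ for each face but one.

Let $\tau(w)\in\mathbb K[t][[z]]$ be the total weight of the maps whose root vertex reads $w$, starting from the root half-edge, with $\tau(1)=1$. Re-rooting gives $\tau(ab)=\tau(ba)$. A word of length $\ell$ has $\tau(w)=O(z^{\ell/2})$, so $\tau$ extends linearly to formal series in the letters. Set

$$U_j:=\sum_{w} g(X_jw)\,w,\qquad \rho_j:=\frac1z\sum_k (C^{-1})_{jk}X_k-U_j,\qquad \partial_jw:=\sum_{w=w'X_jw''}w'\otimes w''.$$

The root edge either can be contracted, or is a loop that splits the map in two. Hence

$$\tau(X_iw)=z\sum_jC_{ij}\big(\tau(U_jw)+t\,(\tau\otimes\tau)(\partial_jw)\big),\quad\text{that is,}\quad \tau(\rho_jw)=t\,(\tau\otimes\tau)(\partial_jw). \tag{2}$$

These are also the planar loop equations of a general multi-matrix model [16].

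Give each letter a positive integer size, and let $|w|$ be the total size of a word. In our applications all sizes are $1$. Let $I_m$ be the set of *polynomials* in $\mathbb K(z)\langle X_1,\dots,X_n\rangle$ that are linear combinations of products $a\rho_jb$, where $a,b$ are words with $|a|+|b|\le m$. We say that the model is *of finite type* if the following two conditions hold.

- **(F1)** For each $j$ there is $d_j\in\mathbb K\langle X_1,\dots,X_n\rangle$, with constant term $1$, such that $d_jU_j$ is a polynomial.
- **(F2)** Every word $w$ of large enough size is congruent modulo $I_{|w|}$ to a linear combination of words of smaller size.

Condition (F1) is automatic when vertex degrees are bounded. Condition (F2) says that the algebra with relations $\rho_j=0$, the Jacobi algebra, is finite-dimensional, with some control on the rewriting.

**Theorem 1.** *In a vertex model of finite type, the series $\sum_{k\ge0}\tau(wP^k)u^k$ is algebraic over $\mathbb K(z,t,u)$ for all polynomials $w,P\in\mathbb K\langle X_1,\dots,X_n\rangle$. In particular, every $\tau(w)$ is algebraic.*

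The idea is to let a single catalytic variable mark the powers of a well-chosen polynomial $P$. For any $P$, rewriting long words in their middle closes the equations (2) on finitely many series (Lemma 5). If $P$ lifts a suitable idempotent of the Jacobi algebra (Lemma 4), the closed system takes the form (1) after a change of variables.

Our main application is the Potts model with colour-dependent weights. Vertices take colours $1,\dots,q$. An edge has weight $z\nu_i$ if both its ends have colour $i$, and weight $z$ otherwise. A non-root vertex of colour $i$ and degree $d$ has weight $g_{i,d}$. Given integers $p_i\ge2$, we say that the weights have *type* $(p_1,\dots,p_q)$ if

$$\gamma_i(y):=\sum_{d\geq1} g_{i,d}\,y^{d-1}=\frac{N_i(y)}{D_i(y)},\qquad \deg N_i\le p_i,\quad \deg D_i<p_i,\quad D_i(0)=1,$$

with polynomials $N_i,D_i$. This includes arbitrary weights on the degrees $d\le p_i+1$. Let $M(u)$ be the generating function of these maps with root vertex of colour $1$, where $u$ marks the root degree and $t$ marks faces as above. Let $T$ be the tree made of a centre and $q$ paths attached to it, with $p_1-1,\dots,p_q-1$ vertices. It is a Dynkin diagram exactly when

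$$q\le2,\qquad\text{or}\qquad q=3\ \text{ and }\ \frac1{p_1}+\frac1{p_2}+\frac1{p_3}>1 .$$

**Theorem 2.**

1. *If $T$ is a Dynkin diagram, then $M(u)$ is algebraic over $\mathbb K(z,t,u)$ for all weights of type $(p_1,\dots,p_q)$. So is the generating function in which the root vertex is weighted like the other vertices.*
2. *Otherwise there are complex weights of this type for which $M(u)$ is not D-finite in $u$. Consequently it is not D-finite when the weights are indeterminates.*

**Corollary 3.** *Let $J$ be any symmetric $3\times3$ matrix over $\mathbb K$ and let $h_1,h_2,h_3\in\mathbb K$. Weight each map by the partition function*

$$\sum_{\sigma:\,\mathrm{vertices}\to\{1,2,3\}}\ \prod_{\text{edges }\{x,x'\}}J_{\sigma(x)\sigma(x')}\prod_{\text{vertices }x}h_{\sigma(x)}.$$

*Then the generating function of rooted planar maps, counted by edges and faces, is algebraic. The same holds for rooted cubic planar maps.*

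Two-state models have long been known to be algebraic [4, 7], and their loop equations were closed by Staudacher [21]. Eynard [12] treated chains of matrices, and alternating boundaries are the subject of recent work [1]. The Potts model with equivalent colours was studied by matrix methods in [18, 9, 13, 22]. Bernardi and Bousquet-Mélou [2] proved it algebraic on general maps and on triangulations for $q=2+2\cos(j\pi/m)$, $q\ne0,4$. These works rely on a chain structure or on the symmetry between colours. To our knowledge, Theorem 1, the three-colour case of Theorem 2(1) and Corollary 3 are new, as is the classification.

Several ingredients come from earlier work. The auxiliary letter used for the Potts model is Kazakov's [18], and the linear continuation rules in the proof of Theorem 2(2) extend those of [9, 22]. Ferrari [14] related the solvability of certain matrix models to their classical equations of motion. Root systems govern other matrix models in the work of Kostov [19] and of Borot and Eynard [3].

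**Example 1.** The Ising model in a magnetic field on cubic maps has two letters. Since $z$ is redundant we set $z=1$, and then $\rho_1=X-cY-gX^2$ and $\rho_2=Y-cX-hY^2$. This known case is small enough to show the whole reduction.

**Example 2.** Take three colours, whose vertices have degrees at most $3$, $4$ and $6$ respectively. Then $T=E_8$, and $M(u)$ is algebraic for all weights. If the bound $6$ is raised to $7$, then $M(u)$ is generically not D-finite. The bounds $(3,3,d)$ give algebraic series for every $d$, whereas $(4,4,4)$ and $(3,3,3,3)$ do not.

Section 2 carries out the method on Example 1. Section 3 contains the proofs, and Section 4 summarizes the method and lists open problems.

## 2 The case of two states on cubic maps

Consider Example 1 with $c\neq0,\pm1$. Put $R:=(1-uX)^{-1}$ and $W_k:=\tau(Y^kR)$, and let $\Delta$ act on $u$. Inserting a factor $X$ next to $R$ amounts to applying $\Delta$, and $\partial_1R=uR\otimes R$. Computing $\tau(\rho_1R)$, $\tau(\rho_1RY)$ and $\tau(\rho_2R)$ by (2) gives

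$$\begin{aligned}\Delta W_0-cW_1-g\Delta^2W_0&=tuW_0^2,\\ \Delta W_1-cW_2-g\Delta^2W_1&=tuW_0W_1,\\ W_1-c\Delta W_0-hW_2&=0 .\end{aligned}$$

These three equations are closed, as in [21]. Set $G_0:=\Delta W_0$ and $G_1:=W_1$, and eliminate $W_2$:

$$\begin{aligned}G_0-cG_1&=g\Delta G_0+tu(1+uG_0)^2,\\ G_1-cG_0&=\tfrac hc\big(\Delta G_1-g\Delta^2G_1-tu(1+uG_0)G_1\big).\end{aligned}$$

This is not yet of the form (1), because the terms containing $\Delta$ have no small factor. We substitute $u=v/s$ and $t=s^4$. Euler's formula gives $\tau(w)=O(t^{|w|/2})$, so $G_0$ and $G_1$ become elements of $\mathbb K[v][[s]]$. As $\Delta_u=s\Delta_v$, both right-hand sides are now divisible by $s$. Solving the linear system on the left yields a system (1), and the DDE theorem applies.

The general proof has the same two steps: we close the equations, then put them in fixed-point form. The choice $P=X$ no longer suffices, and an idempotent takes its place.

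## 3 Proofs of Theorem 1 and Theorem 2

We shall use the following *specialization principle*. If a power series whose coefficients are polynomials in a parameter $a$ is algebraic, or D-finite in $u$, then so is its value at any $a=a_0$. To see this, divide the annihilating polynomial or operator by the largest possible power of $a-a_0$ and set $a=a_0$. Several parameters are treated one at a time.

**The algebraicity criterion.** Fix a model of finite type. Let $\xi\in(z\mathbb K[[z]])^n$ be the unique solution of the commutative fixed-point system $\xi_i=z\sum_jC_{ij}U_j(\xi)$, so that $\rho_j(\xi)=0$. The polynomials $zd_j\rho_j$ vanish at $\xi$, and their Jacobian matrix there is $C^{-1}$ modulo $z$. Hence $\mathbb L:=\mathbb K(z,\xi)$ is a finite extension of $\mathbb K(z)$.

Let $A:=\mathbb L\langle X_1,\dots,X_n\rangle$. We regard $\tau$ as an $\mathbb L$-linear map from $A$ to $\mathbb K((z))[[t]]$. The $\mathbb L$-span $I$ of $\bigcup_mI_m$ is a two-sided ideal, and $A/I$ is finite-dimensional by (F2). Let $\mathfrak m$ be the ideal generated by the elements $Z_i:=X_i-\xi_i$. It contains $I$.

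**Lemma 4.** *(a) Every element of $\tau(\mathfrak m^k)$ is divisible by $t^{\lceil k/2\rceil}$.*

*(b) There is $P\in\mathfrak m$ such that $P^2-P\in I$ and $\mathfrak m=APA+I$.*

*Proof.* (a) Write $U_j=U_j(\xi)+\widetilde U_j$, where $\widetilde U_j$ is a series in the $Z_i$ with coefficients in $\mathbb K[[z]]$ and no constant term. For a word $w$ in the $Z_i$, equation (2) becomes

$$\tau(Z_iw)=z\sum_jC_{ij}\Big(\tau(\widetilde U_jw)+t\sum_{w=w'Z_jw''}\tau(w')\tau(w'')\Big).$$

By induction on $m$, the image under $\tau$ of any word of length $k$ in the $Z_i$ lies in the ideal $(t^{\lceil k/2\rceil},z^m)$ of $\mathbb K[[z,t]]$. Now let $m\to\infty$.

(b) The polynomials $zd_j\rho_j$ lie in $I$ and have an invertible Jacobian matrix at $\xi$. They therefore span $\mathfrak m/\mathfrak m^2$, and the ideal $\mathfrak n:=\mathfrak m/I$ of $A/I$ satisfies $\mathfrak n^2=\mathfrak n$.

Modulo the radical of $A/I$, the image of $\mathfrak n$ is generated by an idempotent. The radical is nilpotent, so this idempotent lifts to an idempotent $e\in\mathfrak n$. The quotient of $\mathfrak n$ by the ideal generated by $e$ is nilpotent and equal to its square, hence zero. Take for $P$ any lift of $e$. ∎

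For any $P\in A$, put $R:=\sum_{k\ge0}u^kP^k$ and $F(w):=\tau(wR)$. Then $F(w)|_{u=0}=\tau(w)$ and $\Delta F(w)=F(wP)$.

**Lemma 5.** *For every $P\in A$ there is a finite set $B$ of words, spanning $A/I$, such that*

$$\tau(A)\subset\mathbb L[t,\tau(B)],\qquad F(A)\subset\mathcal R:=\mathbb L[t,u,\tau(B),F(B)],\qquad \tau(I)+F(I)\subset t\mathcal R .$$

*Proof.* Write $\partial_jP=\sum P'\otimes P''$, so that $\partial_jR=u\sum RP'\otimes P''R$. For words $a,b$ we have $F(a\rho_jb)=\tau(\rho_j\,bRa)$. Thus (2) gives

$$F(a\rho_jb)=t\Big(\sum_{b=b'X_jb''}\tau(b')F(ab'')+\sum_{a=a'X_ja''}F(a'b)\tau(a'')+u\sum F(P'b)F(aP'')\Big). \tag{3}$$

Suppose that (F2) holds for all words of size at least $m_0$. Let $m_1$ be $m_0$ plus twice the largest size of a letter, and let $m_2$ be the largest size of a word occurring in $P$. Let $B$ consist of all words of size at most $2(m_1+m_2)$. It spans $A/I$.

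A word $w\notin B$ factors as $w_1w_2w_3$ with $m_0\le|w_2|\le m_1$ and $|w_1|,|w_3|\le|w|/2$. Applying (F2) to $w_2$ expresses $w$ as a linear combination of smaller words and of products $a\rho_jb$ with

$$|a|+|b|\le|w|,\qquad |a|,|b|\le |w|/2+m_1 .$$

For these products, every word on the right of (3) is smaller than $w$. In the first two sums a letter has been removed, and in the third the size is at most $|w|/2+m_1+m_2<|w|$.

The first inclusion follows by induction on the size, using (3) at $u=0$. The second follows by the same induction, using (3) itself. The third is then a consequence of (3). ∎

*Proof of Theorem 1.* First take $P$ as in Lemma 4, and let $b\in B$. The series $F(b)-\Delta F(b)=F(b(1-P))$ has divided difference $F(b(P-P^2))$, which lies in $t\mathcal R$. Therefore

$$F(b)-\Delta F(b)\equiv\tau\big(b(1-P)\big)\pmod{t\mathcal R}.$$

Since $A=\mathbb L+APA+I$, we can write $b(1-P)\equiv\varepsilon_b+\sum_ka_kPa_k'$ modulo $I$, with $\varepsilon_b\in\mathbb L$. We can also write $\sum_ka_k'a_k\equiv\sum_{b'\in B}\ell_{bb'}b'$ modulo $I$, with $\ell_{bb'}\in\mathbb L$. By cyclicity and Lemma 5,

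$$\tau\big(b(1-P)\big)\equiv\varepsilon_b+\sum_{b'}\ell_{bb'}\,\tau(b'P)\pmod{t\mathcal R}.$$

Now $\tau(b'P)=[u^1]F(b')$ and $\tau(b')=[u^0]F(b')$. Hence there are polynomials $\Phi_b$ over $\mathbb L$ such that

$$F(b)=\varepsilon_b+\Delta F(b)+\sum_{b'\in B}\ell_{bb'}[u^1]F(b')+t\,\Phi_b\big(t,u,[u^0]F(B),F(B)\big). \tag{4}$$

Choose an integer $N\ge3$ larger than the degree in $u$ of every $\Phi_b$. Let $G_b(s,v)$ be $F(b)$ evaluated at $t=s^N$, $u=v/s$. By Lemma 4(a), $[v^k]G_b=O(s^{k(N/2-1)})$, so $G_b\in\mathbb K((z))[v][[s]]$. Under this substitution,

$$\Delta_uF(b)=s\,\Delta G_b,\qquad [u^1]F(b)=s\,(\Delta G_b-v\Delta^2G_b),\qquad [u^0]F(b)=G_b-v\Delta G_b ,$$

and $t\Phi_b$ becomes $s$ times a polynomial. So (4) is a system of the form (1) over $\mathbb L$. Its solution is unique over $\mathbb K((z))$ as well, and the DDE theorem shows that each $G_b$ is algebraic over $\mathbb L(s,v)$. Setting $v=0$, we find that each $\tau(b)$ is algebraic over $\mathbb K(z,t)$. By Lemma 5, so is every $\tau(w)$.

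Now let $P$ be arbitrary, with its own set $B$. By Lemma 5, the identities $F(b)=\tau(b)+uF(bP)$ form a finite polynomial system for the series $F(b)$ over the field $\mathbb L(t,\tau(B),u)$. Its Jacobian matrix is the identity at $u=0$. Hence the $F(b)$ are algebraic over this field, and so over $\mathbb K(z,t,u)$. Lemma 5 extends this to every $F(w)$. ∎

**The Dynkin case.** We encode the Potts model with letters $Y_1,\dots,Y_q$ and an auxiliary letter $X$, which has index $0$. Put $g(Y_i^d):=g_{i,d}$ and give all other words weight $0$. Put $C_{ii}:=\nu_i$ for $i\ge1$, and set all other entries of $C$ equal to $1$. The letter $X$ can only occur at the root vertex, so $M(u)=\sum_d\tau(Y_1^d)u^d$.

Assume $\nu_i\ne1$, and let $c_i:=1/(\nu_i-1)$ and $\kappa:=1+\sum_ic_i$. The quadratic form of $C^{-1}$ is $x^2+\sum_ic_i(y_i-x)^2$. Hence

$$z\rho_0=\kappa X-\sum_ic_iY_i,\qquad z\rho_i=c_i(Y_i-X)-z\gamma_i(Y_i). \tag{5}$$

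The next lemma is known; we recall the construction of [8]. It uses the classical fact that the preprojective algebra of a Dynkin diagram is finite-dimensional [15, 10]. This algebra is the path algebra of the doubled quiver, modulo the relation $\sum_a(aa^*-a^*a)$.

**Lemma 6.** *If $T$ is a Dynkin diagram, the algebra $S$ with generators $Y_1,\dots,Y_q$ and relations $Y_i^{p_i}=0$ and $\sum_iY_i=0$ is finite-dimensional.*

*Proof.* Place $S$ at the centre of $T$, and $Y_i^kS$ at the $k$-th vertex of the $i$-th path. Along this path, let the outward arrows act as multiplication by $Y_i$ and the inward arrows as inclusions. The relations of $S$ make this a module over the preprojective algebra. That algebra is graded and finite-dimensional, so all long paths act as zero. Hence all long words vanish in $S$. ∎

*Proof of Theorem 2(1).* By specialization, we may assume that the $\nu_i$ and the coefficients of the $N_i$ and $D_i$ are indeterminates. Condition (F1) holds with $d_i=D_i(Y_i)$ and $d_0=1$. By (5),

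$$z\rho_0\in I_0,\qquad c_i[Y_i,X]=z[\rho_i,Y_i]\in I_1,\qquad zD_i(Y_i)\rho_i\in I_{p_i-1}.$$

Let $n_i:=[y^{p_i}]N_i$, $e_i:=[y^{p_i-1}]D_i$ and $\theta_i:=c_ie_i/(c_ie_i-zn_i)$. Up to non-zero scalars, the top-degree parts of these three polynomials are

$$\kappa X-\sum_ic_iY_i,\qquad [Y_i,X],\qquad Y_i^{p_i-1}(Y_i-\theta_iX).$$

Let $\mathfrak a$ be the homogeneous ideal that they generate. Each generator of degree $d$ is congruent modulo $I_{d-1}$ to terms of lower degree. So (F2) follows once we show that $\overline A:=\mathbb K(z)\langle X,Y_1,\dots,Y_q\rangle/\mathfrak a$ is finite-dimensional. This algebra is a variant of the central extensions studied in [11].

The element $X$ is central in $\overline A$, and $\overline A/X\overline A$ is finite-dimensional by Lemma 6, after rescaling the $Y_i$. Hence $\overline A$ is a finitely generated graded $\mathbb K(z)[X]$-module. Suppose that its rank $m$ is positive. Then $\overline A/(X-1)$ is an algebra of dimension $m$, in whose regular representation $Y_i$ has eigenvalues in $\{0,\theta_i\}$. Taking traces in the linear relation gives

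$$\kappa m=\sum_ic_i\theta_im_i\qquad\text{with } m_i\in\mathbb N.$$

This is impossible, because $\kappa\ne0$ and the $\theta_i$ are algebraically independent over $\mathbb Q(c_1,\dots,c_q)$. Thus $m=0$, the model is of finite type, and Theorem 1 applies to $M(u)$.

When the root vertex is weighted like the others, the series for root colour $i$ is $\tau(\gamma_i(Y_i)Y_i)$. By (2) and (5) it equals $c_i\,\tau((Y_i-X)Y_i)/z-t$, which is algebraic too. ∎

*Proof of Corollary 3.* By specialization, we may assume that the entries of $J$ are indeterminates. In an algebraic extension of the ground field, choose $b_1,b_2,b_3$ with $b_ib_j=J_{ij}$ for $i\ne j$. Put $\nu_i:=J_{ii}/b_i^2$, and move each factor $b_i$ from its edge to the adjacent vertex. We obtain a Potts model with $\gamma_i=h_ib_i/(1-b_iy)$ for all maps, and $\gamma_i=h_ib_i^3y^2$ for cubic maps. Both have type $(2,2,2)$, for which $T=D_4$. ∎

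**The remaining types.** Suppose that $T$ is not a Dynkin diagram. Setting weights to zero, while keeping colour $1$, reduces the type to a permutation of

$$(2,2,2,2),\qquad(3,3,3),\qquad(2,4,4),\qquad(2,3,6).$$

We may therefore assume that $T$ is an affine Dynkin diagram. Then $\sum_i1/p_i=q-2$.

Take $\nu_i=2$, so that $c_i=1$ and $\kappa=q+1$. Take $\gamma_i\in y^2\mathbb C[y]$ of degree $p_i$, and put $f_i(y):=y-\gamma_i(y)$. We choose the $\gamma_i$ generically, so that the $\sum_i(p_i-1)$ critical values of the $f_i$ are distinct and non-zero.

All non-root vertices now have degree at least $3$. By Euler's formula, a map contributing to $[t^k]\tau(w)$ has at most $3k$ edges and satisfies $|w|\le2k$. So we may set $z=1$, and then $\rho_i=f_i(Y_i)-X$. The number of labelled maps grows at most exponentially with the number of edges. Hence, for small complex $t$, we have $|\tau(w)|\le2r^{|w|}$ for some $r=O(|t|^{1/2})$. The series

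$$W(x):=\tau\Big(\frac1{x-X}\Big),\qquad W_i(y):=\tau\Big(\frac1{y-Y_i}\Big),\qquad H_i(x,y):=\tau\Big(\frac1{y-Y_i}\,\frac1{x-X}\Big)$$

therefore converge for $|x|,|y|>r$. Define

$$\chi_i(y):=f_i(y)-tW_i(y),\qquad E_i(x,y):=f_i(y)-x-t\,\tau\Big(\frac{f_i(y)-f_i(Y_i)}{y-Y_i}\,\frac1{x-X}\Big).$$

Note that $E_i$ is a polynomial of degree $p_i$ in $y$. Apply (2) to $\rho_i(y-Y_i)^{-1}(x-X)^{-1}$ and to $\rho_0(x-X)^{-1}$. After rearranging, we get

$$(\chi_i(y)-x)\,(1-tH_i(x,y))=E_i(x,y), \tag{6}$$

$$\kappa(xW-1)-\sum_i\tau\Big(\frac{Y_i}{x-X}\Big)=tW^2. \tag{7}$$

Let $\eta_{i,1},\dots,\eta_{i,p_i}$ be the branches of $f_i^{-1}$ near $0$, with $\eta_{i,1}(x)=x+O(x^2)$. Fix a closed disc $\mathbb D=\{|x|\le\epsilon\}$ that contains no critical value, and on which the function $\kappa x-\sum_i\eta_{i,1}(x)=x+O(x^2)$ vanishes only at $0$.

**Lemma 7.** *Let $t\ne0$ be small. On the annulus $r<|x|\le\epsilon$, the roots of $E_i(x,\cdot)$ are holomorphic functions $y_{i,1},\dots,y_{i,p_i}$ with the following properties.*

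*(a) For $k\geq2$, the root $y_{i,k}$ extends holomorphically to $\mathbb D$ and satisfies $\chi_i(y_{i,k}(x))=x$.*

*(b) The function $\sum_ky_{i,k}-tW$ is constant. In particular, $\sigma_i:=y_{i,1}-tW$ extends holomorphically to $\mathbb D$.*

*(c) Let $\lambda:=\kappa x-\sum_i\sigma_i-2tW$. Then $\lambda^2$ extends holomorphically to $\mathbb D$, where it has exactly two zeros, both simple.*

*Proof.* For $k\ge2$, the function $\eta_{i,k}$ stays away from $0$ on $\mathbb D$, and $\chi_i\to f_i$ near its image as $t\to0$. So $\chi_i(y)=x$ has a holomorphic solution $y_{i,k}$ on $\mathbb D$, close to $\eta_{i,k}$. By (6), these are $p_i-1$ distinct roots of $E_i$ on the annulus. Let $y_{i,1}$ be the remaining root. This proves (a).

Write $p=p_i$ and

$$f_i=\beta(y^p+\varphi y^{p-1}+\cdots),\qquad E_i=\beta\,(y-y_{i,1})(y^{p-1}+\pi y^{p-2}+\cdots).$$

The coefficients of the last factor are holomorphic on $\mathbb D$. Comparing the coefficients of $y^{p-1}$ in $E_i$ gives $\sum_ky_{i,k}=tW-\varphi$ and $\sigma_i=\pi-\varphi$. This proves (b).

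Comparing the coefficients of $y^{p-2}$ gives, modulo functions holomorphic on $\mathbb D$,

$$t\,\tau\Big(\frac{Y_i}{x-X}\Big)\equiv\pi y_{i,1}-\varphi\, tW\equiv\sigma_i\,tW.$$

By (7), the function $tW(\kappa x-\sum_i\sigma_i)-(tW)^2$ is then holomorphic on $\mathbb D$, and so is $\lambda^2$.

On $|x|=\epsilon$, the function $\lambda$ tends to $\kappa x-\sum_i\eta_{i,1}$ as $t\to0$. Hence $\lambda^2$ has two zeros in $\mathbb D$, counted with multiplicity. If they coincided, then $\lambda$ would be holomorphic on $\mathbb D$ and $W$ would be entire. This contradicts $W\sim1/x$ at infinity. ∎

**Lemma 8.** *Let $t\ne0$ be small. There are an integer $h\ge1$ and a polynomial $\ell(x)$ of degree $1$ such that, for every $n\in\mathbb Z$, the function*

$$\psi_n:=y_{1,p_1}+h\,(n^2\ell+n\lambda)$$

*is an analytic continuation of $y_{1,p_1}$.*

*Proof.* We work with germs at $x=\epsilon$ and use two kinds of loops.

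A simple loop around one critical value transposes two roots of one polynomial $f_i(y)-x$, and fixes all the other roots. Since each $f_i(y)-x$ is irreducible, these transpositions generate $\prod_i\mathfrak S_{p_i}$. Fix loops in $|x|\ge\epsilon$ that realize the adjacent transpositions. For small $t$, they permute the $y_{i,k}$ in the same way and fix $W$.

Next, take a loop in $\mathbb D$ around one zero of $\lambda^2$. By Lemma 7, it fixes $y_{i,k}$ for $k\ge2$ and acts by

$$\lambda\mapsto-\lambda,\qquad tW\mapsto tW+\lambda,\qquad y_{i,1}\mapsto y_{i,1}+\lambda .$$

Let $\Lambda$ be the rational vector space whose basis consists of the simple roots $\alpha_0$ and $\alpha_{i,k}$ ($1\le k<p_i$) of $T$, and one more vector $\omega$. Extend the Cartan form symmetrically to $\Lambda$ by setting $(\omega,\alpha_{1,p_1-1})=-1$ and making $\omega$ orthogonal to all other basis vectors. Define a linear map $\phi$ from $\Lambda$ to germs by

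$$\phi(\alpha_0)=\lambda=\kappa x-\sum_iy_{i,1}+(q-2)tW,\qquad \phi(\alpha_{i,k})=y_{i,k}-y_{i,k+1},\qquad\phi(\omega)=y_{1,p_1}.$$

One checks on the basis that continuing $\phi(\mathbf v)$ along our loops gives $\phi(\mathbf v-(\mathbf v,\alpha)\alpha)$. Here $\alpha=\alpha_{i,k}$ for the transposition $(k,k+1)$ of colour $i$, and $\alpha=\alpha_0$ for the loop in $\mathbb D$. So $\phi$ maps the orbit of $\omega$ under the Weyl group to continuations of $y_{1,p_1}$.

With $m:=\max_ip_i$, the null root of $T$ is $\delta=m\alpha_0+\sum_{i,k}m(1-k/p_i)\alpha_{i,k}$. Lemma 7(b) and $\sum_i1/p_i=q-2$ give

$$\ell:=\phi(\delta)=m\Big(\lambda+\sum_i\Big(y_{i,1}-\frac1{p_i}\sum_ky_{i,k}\Big)\Big)=m\kappa x+\text{constant}.$$

The vector $\delta-\alpha_0$ is a real root [17, Proposition 6.3], so its reflection belongs to the Weyl group. Put $h:=m/p_1=-(\omega,\delta)$ and $\omega_n:=\omega+h(n^2\delta+n\alpha_0)$. The reflection in $\alpha_0$ sends $\omega_n$ to $\omega_{-n}$, and the reflection in $\delta-\alpha_0$ sends it to $\omega_{-n-1}$. Hence every $\omega_n$ lies in the orbit of $\omega$, and $\phi(\omega_n)=\psi_n$. ∎

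*Proof of Theorem 2(2).* Suppose that $M(u)$ is D-finite in $u$ for the weights chosen above. We specialize $z=1$, and then $t$ to a small non-zero value at which the annihilating operator does not vanish identically. Since $W_1(y)=M(1/y)/y$, the function $\chi_1$ is annihilated by a non-zero linear differential operator $L$ with polynomial coefficients.

By Lemma 7(a), $\chi_1$ is a local inverse of $y_{1,p_1}$. The condition that $L$ annihilates the local inverse of a function $\psi$ is an algebraic differential equation for $\psi$, so it persists under analytic continuation. By Lemma 8, it holds for every $\psi_n$. Consequently, every critical value of $\psi_n$ is a singular point of $L$. Indeed,ant an ordinary point a local inverse would extend to a holomorphic function $\chi$ with $\chi(\psi_n(x))=x$, which forces $\psi_n'\ne0$.

Choose a zero $x_0$ of $\lambda^2$ with $\ell(x_0)\ne0$; this is possible because there are two zeros. Use $\lambda$ as a local coordinate above $x_0$. Then $x$ is an even function of $\lambda$, and $x-x_0$ vanishes to order exactly $2$.

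As $n\to\infty$, the function $\psi_n/(hn^2)$ converges uniformly to $\ell(x)$ near $\lambda=0$. The derivative of this limit with respect to $\lambda$ has a simple zero at $0$. By Hurwitz's theorem, $d\psi_n/d\lambda$ vanishes at points $\lambda_n\to0$. We have $\lambda_n\ne0$, because this derivative equals $hn$ at $\lambda=0$. So $\lambda_n$ gives a critical point of $\psi_n$ as a function of $x$, with critical value

$$\psi_n(\lambda_n)\sim hn^2\ell(x_0)\longrightarrow\infty .$$

Thus $L$ has infinitely many singular points, a contradiction. The statement for indeterminate weights follows from the specialization principle. ∎

## 4 Summary and future work

For a vertex model of finite type, the proof of Theorem 1 gives the following procedure.

1. Find rewriting rules as in (F2).
2. Find an idempotent generator of $\mathfrak m/I$ and lift it to a polynomial $P$.
3. Use (3) to obtain the finite system (4), and rescale it to the form (1).
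4. Solve this system with the algorithm of [20].

For the Potts model, one graph controls both sides of the classification. Its preprojective algebra closes the equations, and its Weyl group describes the analytic continuation of their solution.

**Future work.** The following questions remain open.

1. Theorem 2(2) concerns generic weights and the series that marks the root degree. Is the unmarked series also non-D-finite for every non-Dynkin type? It is for type $(3,3,3)$: on quartic maps, the choice $\nu_i=-2$ counts Eulerian orientations up to a simple factor, and their generating function is not D-finite [5].
2. We prove a converse to Theorem 1 only for the Potts family. Is there one for general vertex models with generic weights? We also do not know whether (F2) can be weakened to the finite-dimensionality of $A/I$.
3. Our models have an integer number of states, so they do not include the non-integer values of $q$ in [2]. It would be natural to extend the criterion to maps with coloured faces, and to higher genus.
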